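\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Main}{Theorem}
\newtheorem*{Known}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\fC}{\mathfrak C}
\newcommand{\bc}{\mathbf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Lip}{Lip}

\title[Cauchy law for toral translations]{An elementary proof of the Cauchy law\\
for toral translations and boxes}
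\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dolgopyat and Fayad proved that the discrepancy of a random Kronecker sequence
in a random box of $\T^d$, divided by $\ln^d N$, has a Cauchy limit. We give a
short proof that makes no use of the space of lattices. Mixing of the Cartan
action is replaced by Parseval's identity on the torus of translation vectors.
The proof applies to each fixed box outside an explicit null set, and in
particular to straight boxes with irrational sides.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Discrepancy of Kronecker sequences in boxes}
Under a typical translation $x\mapsto x+\alpha$ of $\T^d=\R^d/\Z^d$, every orbit
visits a box $\cC$ with frequency $\Vol(\cC)$. The error after $N$ steps is the
discrepancy
\[
D(\alpha,x,\cC,N)=\sum_{n=1}^{N}\one_\cC(x+n\alpha)-N\Vol(\cC).
\]
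For almost every $\alpha$, the discrepancy in straight boxes is at most
$(\ln N)^d$ times a power of $\ln\ln N$, and the exponent $d$ is optimal. This is
due to Khinchine for $d=1$ and to Beck \cite{Beck} in general.

A limit law appears when $\alpha$ and $x$ are chosen at random. On the circle,
Kesten found it by means of continued fractions, and Borda later evaluated the
constant.

\begin{Known}[\cite{K1,K2,Borda}]
Let $\cC\subset\T$ be an arc of length in $(0,1)$ and let $(\alpha,x)$ be uniform
on $\T^2$. The distribution function of $3\pi D(\alpha,x,\cC,N)/\ln N$ tends to the
Cauchy distribution function $\fC(z)=\frac12+\frac1\pi\arctan z$.
\end{Known}

Dolgopyat and Fayad obtained the higher dimensional version for a box which is
itself random. Write $C_u=\prod_{i=1}^d[-u_i,u_i]$ and fix $0<u_i^-<u_i^+<1/2$. Let
$G_\eta$ be the set of $U\in{\rm SL}_d(\R)$ whose entries differ from those of the
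identity by less than $\eta$, and let $\lambda$ be the normalized volume on
\[
X=\Big\{(\alpha,x,u,U)\in\T^d\times\T^d\times\prod_i[u_i^-,u_i^+]\times G_\eta\Big\}.
\]
Here $\eta>0$ is small, so that all the boxes $UC_u$ lie in $(-\frac12,\frac12)^d$.

\begin{Main}[Dolgopyat and Fayad \cite{DF}]\label{ThRandom}
For every $d\ge1$ and $z\in\R$,
\[
\lim_{N\to\infty}\lambda\Big\{\frac{D(\alpha,x,UC_u,N)}{(\ln N)^d}\le z\Big\}
=\fC(z/\rho),
\]
where
\begin{equation}\label{DefRho}
\rho=\frac{(2/\pi)^d}{\zeta(d+1)\,d!}\int_{[0,1]^{d+2}}
\bigg|\sum_{j=1}^\infty
\frac{\sin(\pi jy_{d+1})\cos(2\pi jy_{d+2})}{j^{d+1}}
\prod_{i=1}^d\sin(2\pi jy_i)\bigg|\,dy .
\end{equation}
\end{Main}

In \cite[Theorem 1]{DF} the limit is printed as $\fC(\rho z)$. This is a misprint:
$\rho$ is the scale of the law, as it is in Lemma 2.2 and Theorem 9.1 of that
paper. See also Remark \ref{RkOne} below.

The purpose of this note is to prove Theorem \ref{ThRandom} by elementary means.
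The argument has no use for the randomness of the box. Let $U\in{\rm SL}_d(\R)$. We
call a box $UC_u\subset(-\frac12,\frac12)^d$ \emph{irrational} if
\begin{equation}\label{Irr}
U(n_1u_1,\dots,n_du_d)\notin\Q^d\qquad\text{for all }n\in\Z^d\setminus\{0\}.
\end{equation}
For a straight box this says that every side has irrational length.

\begin{Main}\label{ThFixed}
Let $\cC$ be an irrational box and let $(\alpha,x)$ be uniform on $\T^{2d}$. Then
$D(\alpha,x,\cC,N)/(\rho\ln^dN)$ converges in distribution to the standard Cauchy law.
\end{Main}

For a given $U$, condition \eqref{Irr} can fail only if some $u_i$ belongs to a
certain countable set. Hence Theorem \ref{ThRandom} follows from
Theorem \ref{ThFixed} by integrating over $(u,U)$.

The proof in \cite{DF} rests on a Poisson limit theorem for the visits of the
Cartan action to the cusp of ${\rm SL}_{d+1}(\R)/{\rm SL}_{d+1}(\Z)$. It uses
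exponential mixing, effective equidistribution of unipotent curves and Rogers'
formula. Trevisan \cite{Tr} adapted that method to lattice points in
parallelograms. Other Poisson theorems for shrinking targets were derived from
multiple mixing in \cite{DFL,BG}, and the central limit theorem of \cite{BFG} for
multiplicative approximation also goes through the space of lattices. Whether
the extra randomness in Theorem \ref{ThRandom} can be dropped is asked in
\cite[\S3.2]{DFsurvey}. The seminar abstract \cite{Sem} announces work in
progress that removes it by means of equidistribution results for affine
lattices, so we claim no priority for the statement of Theorem \ref{ThFixed}.

\subsection{Plan of the paper}
Section \ref{ScPrelim} collects counting lemmas and a classical overlap estimate.
In Section \ref{ScReduction} a single $L^2$ bound discards all the Fourier modes $k$
except those for which $\ip k\alpha$ is very close to an integer. Section
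\ref{ScSmall} reduces Theorem \ref{ThFixed} to Theorem \ref{ThProduct}, according to
which the characteristic function of the remaining sum can be computed as if its
terms were independent.

Section \ref{ScSpectrum} contains the substitute for mixing. The vectors $\alpha$
that resonate with a given $k$ fill a family of thin parallel slabs. Different
$k$ give nearly disjoint sets of Fourier modes in the variable $\alpha$. By
Parseval's identity, a sum over many $k$ is then evenly spread at all scales above
the \emph{thickness} of the slabs, although a single term is evenly spread only
above their \emph{spacing}. Such a sum is almost uncorrelated with any bounded
function that varies on a coarser scale. In Section \ref{ScProof} we deduce
Theorem \ref{ThProduct} by inserting the resonances one scale after another.
Section \ref{ScDensity} treats initial distributions that are not uniform.

Several ideas are taken from \cite{DF}: the choice of the resonant terms and their
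grouping along primitive vectors (\S3 there), the use of lacunarity to average
over $x$ (\S5, following Kesten), and the recursion over strips of scales with two
scales attached to each resonance (\S6). The combination of a Fourier expansion
over $\Z^{d+1}$ with second moments in $\alpha$ goes back to \cite{Beck}. What is new
is the use of Lemma \ref{LmSpectrum} in place of all the dynamics. In addition,
running the recursion directly on the characteristic function removes the need
for point processes and filtrations.

No result of the papers mentioned above is used. Besides Parseval's identity and
L\'evy's continuity theorem, we need only M\"obius inversion and the divisor bound:
a positive integer $n\le N^2$ has at most $N^{o(1)}$ divisors
\cite[Theorem 315]{HW}.

\section{Preliminaries}\label{ScPrelim}

\subsection{Notation}
From now on the box $\cC=UC_u$ is fixed and $N$ is large. We put $L=\ln N$ and
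$e(z)=e^{2\pi iz}$, and $|\cdot|$ is the Euclidean norm. In Sections \ref{ScPrelim}
and \ref{ScReduction} the constants in $\ll$, $\asymp$ and $O(\cdot)$ depend only on
$d$, $u$ and $U$.

For $k\in\R^d$ let $\bar k=U^{T}k$ and
\[
K(k)=\prod_{i=1}^d\max(1,|\bar k_i|),\qquad p_k=\frac1{K(k)L^d},\qquad
\ell_i(k)=\log_N\max(1,|\bar k_i|).
\]
We write $\ell=(\ell_1,\dots,\ell_d)$. If $k\in\Z^d$ and $j\in\Z$ are nonzero, then
$\max_i|\bar k_i|\asymp|k|\ge1$, and therefore
\begin{equation}\label{KBounds}
|k|\ll K(k),\qquad K(jk)\gg|j|K(k).
\end{equation}
Let $\Z^d_>$ be the set of nonzero integer vectors whose first nonzero coordinate
is positive. The greatest common divisor of the coordinates of $k$ is denoted by
$q_k$, and $r\mid k$ means $r\mid q_k$. The functions of Euler and M\"obius are
denoted by $\varphi$ and $\mu$.

\subsection{Sums over frequencies}

\begin{lemma}\label{LmCount}
\textup{(a)} Let $\gamma\in\R^d$ and let $B\subset[0,\infty)^d$ be a bounded set whose
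boundary has measure zero. Then
\[
\lim_{N\to\infty}\sum_{k\in\Z^d:\ \ell(k)\in B}p_k\,e(\ip k\gamma)=
\begin{cases}2^d\Vol(B)&\text{if }\gamma\in\Z^d,\\0&\text{otherwise.}\end{cases}
\]
In particular $\sum_{K(k)\le N}p_k\ll1$.

\textup{(b)} $\sum_{K(k)>N}Np_k^2\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
(a) Since $\det U=1$, the map $\ell$ sends the measure $p_z\,dz$ on $\R^d$ to the
$d$-th power of the measure $2\,{\rm Leb}+2L^{-1}{\rm Dirac}_0$ on $[0,\infty)$. If
$|z'-z|\le\sqrt d$, then $|\ell(z')-\ell(z)|\ll1/L$ and $p_{z'}\asymp p_z$. If moreover
$\min_i\ell_i(z)\ge L^{-1/2}$, then $p_{z'}=(1+o(1))p_z$. Thus, for $F$ continuous with
compact support, the function $P(z)=p_zF(\ell(z))$ satisfies
\[
\int_{\R^d}\sup_{|z'-z|\le\sqrt d}|P(z')-P(z)|\,dz\to0 .
\]
It follows that $\sum_kP(k)\to2^d\int_{[0,\infty)^d}F$. It also follows, for each basis
vector $\mathbf e_j$, that
\[
\Big|(1-e(\gamma_j))\sum_kP(k)e(\ip k\gamma)\Big|
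\le\sum_k|P(k+\mathbf e_j)-P(k)|\to0 .
\]
This is the claim with $F$ in place of $\one_B$. To conclude, squeeze $\one_B$ between
two such functions with nearly equal integrals.

(b) If $K(k)>N$, then $N/K(k)\le(N/K(k))^{1/L}\ll K(k)^{-1/L}$. So the sum is
$\ll L^{-2d}\int_{\R^d}K(z)^{-1-1/L}dz=L^{-2d}(2+2L)^d$.
\end{proof}

Given $0<\eps<1/2$, set
\[
\cK=\{k\in\Z^d_>:\ \min_i|\bar k_i|>1,\ K(k)\le N^{1-\eps}\},\qquad
\beta_k=(|\bar k_1|u_1,\dots,|\bar k_d|u_d).
\]
Note that $k\in\pm\cK$ if and only if $\ell(k)$ lies in the simplex
$\Delta=\{\ell_i>0,\ \sum_i\ell_i\le1-\eps\}$, whose volume is $(1-\eps)^d/d!$. The next
lemma is the only place where \eqref{Irr} is needed.

\begin{lemma}\label{LmWeyl}
Let the box be irrational, and let $\Psi$ be a continuous function on $\T^d$ which is
even in each variable. Then
\[
\lim_{N\to\infty}\sum_{k\in\cK}\frac{\varphi(q_k)}{q_k}\,p_k\Psi(\beta_k)
=\bc\,(1-\eps)^d\int_{\T^d}\Psi,\qquad \bc=\frac{2^{d-1}}{\zeta(d+1)\,d!}.
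\]
\end{lemma}

\begin{proof}
By evenness, the sum equals
\[
\frac12\sum_{\ell(k)\in\Delta}\frac{\varphi(q_k)}{q_k}\,p_k\,
\Psi(\bar k_1u_1,\dots,\bar k_du_d).
\]
We show that this has the stated limit for every continuous $\Psi$. The total
weight is bounded, so we may take $\Psi(y)=e(\ip ny)$ with $n\in\Z^d$. Put
$\gamma=U(n_1u_1,\dots,n_du_d)$. As $\varphi(q_k)/q_k=\sum_{r\mid k}\mu(r)/r$, the
expression becomes
\[
\frac12\sum_{r\ge1}\frac{\mu(r)}r\,\Sigma_r,\qquad
\Sigma_r=\sum_{\ell(k)\in\Delta,\ r\mid k}p_k\,e(\ip k\gamma).
\]
Insert $\one_{r\mid k}=r^{-d}\sum_{a\in(\Z/r\Z)^d}e(\ip ka/r)$. By Lemma \ref{LmCount}(a)
and \eqref{Irr}, $\Sigma_r$ tends to $2^d\Vol(\Delta)r^{-d}$ if $n=0$ and to $0$ otherwise.
Moreover \eqref{KBounds} gives $\Sigma_r\ll r^{-1}\sum_{K(k)\le N}p_k\ll r^{-1}$. We may
therefore pass to the limit term by term, and
$\sum_r\mu(r)r^{-d-1}=1/\zeta(d+1)$.
\end{proof}

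\subsection{First and second moments}
For $k\in\Z^d_>$ and $f:\R\to\mathbb C$ define
\[
S_kf(\alpha)=\sum_{m\in\Z:\ \gcd(m,q_k)=1}f(\ip k\alpha-m).
\]
This is a function of $\ip{k/q_k}\alpha$ mod $1$, hence a function on $\T^d$. Let
$A_k(w)\subset\T^d$ be the set where $S_k\one_{[-w,w]}\ne0$. The following facts are
classical, see \cite{DS,Sp}. In them $\alpha$ is uniform on $\T^d$.

\begin{lemma}\label{LmMoments}
\textup{(a)} If $f$ is integrable, then $\E S_kf=\frac{\varphi(q_k)}{q_k}\int_\R f$. In
particular $\Prob(A_k(w))\le2w$.

\textup{(b)} If $k,k'\in\Z^d_>$ are distinct, then
$\Prob(A_k(w)\cap A_{k'}(w'))\le8ww'$.
\end{lemma}

\begin{proof}
Write $q=q_k$ and $q'=q_{k'}$. The point $z=\ip{k/q}\alpha$ is uniform on $\T$, so each
residue class of $m$ modulo $q$ contributes $\int_\R f(qz)\,dz$. This gives (a).

If $k$ and $k'$ are not parallel, then $(\ip{k/q}\alpha,\ip{k'/q'}\alpha)$ is uniform on
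$\T^2$, and the two events in (b) are independent. Otherwise $k/q=k'/q'$ and $q\ne q'$.
In the variable $z$, the events are then unions of arcs of radii $w/q$ and $w'/q'$,
centered at the reduced fractions with denominators $q$ and $q'$. Let $g=\gcd(q,q')$.
The difference of two centers, one of each kind, is a nonzero multiple of $g/(qq')$
in $\T$, and each value occurs at most $g$ times. So at most $2(wq'+w'q)$ pairs of
arcs meet. Each intersection has length at most $2\min(w/q,w'/q')$, and (b) follows.
\end{proof}

\section{Discarding the non-resonant terms}\label{ScReduction}

\subsection{The resonant sum}
It is convenient to add a variable $t\in[0,1]$ on which $D=D(\alpha,x,\cC,N)$ does not
depend. From now on $\E$ and $\Prob$ refer to the uniform distribution of $(\alpha,x,t)$.
To a pair $(k,m)\in\Z^d\times\Z$ we attach the numbers
\[
\theta=\ip k\alpha-m,\qquad \psi=\ip kx+(t+N/2)\,\theta .
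\]
Consider the real function on $\T^{d+2}$ given by
\[
\Gamma(y)=\sum_{j\ne0}e(jy_{d+2})\prod_{i=1}^{d+1}\frac{\sin(2\pi jy_i)}{\pi j}.
\]
It is odd in each of $y_1,\dots,y_{d+1}$. It is also Lipschitz. Indeed it is a linear
combination of the series $\sum_{j\neq0}e(jz)/j^{d+1}$ with
$z=y_{d+2}\pm y_1\pm\dots\pm y_{d+1}$, and this series is a multiple of the periodic
Bernoulli polynomial of degree $d+1\ge2$. Pairing $j$ with $-j$, we can rewrite
\eqref{DefRho} as
\begin{equation}\label{RhoGamma}
\rho=\pi\bc\int_{\T^{d+2}}|\Gamma| .
\end{equation}

Choose an odd Lipschitz function $\kappa=\kappa_\eps$, supported in $[-2/\eps,2/\eps]$,
such that $0\le\omega\kappa(\omega)\le1$ for all $\omega$ and $\kappa(\omega)=1/\omega$ for
$\eps\le|\omega|\le1/\eps$. Define
\[
\bar D=\sum_{k\in\cK}\ \sum_{m:\ \gcd(m,q_k)=1}
\kappa(\theta/p_k)\,\Gamma(\beta_k,N\theta/2,\psi).
\]

\begin{prop}\label{PrReduction}
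$\displaystyle\limsup_{N\to\infty}\E\min\big(1,|L^{-d}D-\bar D|^2\big)\ll\eps.$
\end{prop}

\subsection{Proof of Proposition \ref{PrReduction}}
The Fourier coefficients of $\one_\cC$ are
\[
c_k=\prod_{i=1}^d\frac{\sin(2\pi\bar k_iu_i)}{\pi\bar k_i}=O\Big(\frac1{K(k)}\Big),
\]
where quotients are extended by continuity. Fix $\alpha$. The functions
$e(\ip kx+t\theta)$, $(k,m)\in\Z^{d+1}$, form an orthonormal basis of
$L^2(\T^d\times[0,1])$. In this basis the coefficient of $D$ vanishes if $k=0$, and
otherwise equals
\[
c_k\sum_{n=1}^N\int_0^1e((n-t)\theta)\,dt
=c_k\,e(N\theta/2)\,\frac{\sin(\pi N\theta)}{\pi\theta}.
\]
Collecting the multiples of each primitive pair, we obtain an orthogonal
decomposition
\[
D=\sum_{k\in\Z^d_>}\ \sum_{m:\ \gcd(m,q_k)=1}D_{k,m},\qquad
D_{k,m}=\sum_{j\ne0}c_{jk}\,\frac{\sin(\pi jN\theta)}{\pi j\theta}\,e(j\psi).
\]
By \eqref{KBounds}, the norm of $L^{-d}D_{k,m}$ in $L^2(dx\,dt)$ is
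$\ll p_k\min(N,1/|\theta|)$.

For $k\in\cK$ we have $L^{-d}D_{k,m}=(p_k/\theta)\,\Gamma(\beta_k,N\theta/2,\psi)$. Hence
$L^{-d}D-\bar D$ is a combination of the functions $L^{-d}D_{k,m}$ with coefficients in
$[0,1]$ that do not depend on $(x,t)$. The coefficient vanishes if $k\in\cK$ and
$\eps\le|\theta|/p_k\le1/\eps$. Let $\Theta_k$ be the set of the other values of $\theta$,
so that $\Theta_k=\R$ for $k\notin\cK$. The function $\min(1,\cdot)$ is concave and
subadditive on $[0,\infty)$. Integrating first over $(x,t)$, and then over $\alpha$ with
Lemma \ref{LmMoments}(a), we get
\[
\E\min\big(1,|L^{-d}D-\bar D|^2\big)\ll
\sum_{k\in\Z^d_>}\int_{\Theta_k}\min\Big(1,\ N^2p_k^2,\ \frac{p_k^2}{\theta^2}\Big)d\theta .
\]
The integral is always at most $4\min(p_k,Np_k^2)$, and it is at most $4\eps p_k$ if
$k\in\cK$. The right side is therefore
\[
\ll\eps\sum_{k\in\cK}p_k+\sum_{k\notin\pm\cK,\ K(k)\le N}p_k+\sum_{K(k)>N}Np_k^2 .
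\]
In the middle sum $\ell(k)$ lies in $\{\ell_i\ge0,\ \sum_i\ell_i\le1\}\setminus\Delta$, a set
of volume $O(\eps)$. By Lemma \ref{LmCount} the total is $O(\eps)+o(1)$. \qed

\section{Asymptotic independence of small divisors}\label{ScSmall}

\subsection{The product formula}
Fix $\eps$ and $\tau\in\R$. Implied constants may now depend on them as well, but never
on $N$ or $k$. We take $N$ so large that
\begin{equation}\label{LargeN}
1/N\le p_k\le\eps/8\quad\text{and}\quad|k|\le N\qquad\text{for all }k\in\cK .
\end{equation}
The function $G(\omega,y)=\exp(i\tau\kappa(\omega)\Gamma(y))$ is Lipschitz on
$\R\times\T^{d+2}$, has modulus one, and equals $1$ for $|\omega|\ge2/\eps$. For $k\in\cK$
let
\[
f_k(\theta)=\int_\T G(\theta/p_k,\beta_k,N\theta/2,z)\,dz-1 .
\]

\begin{Main}\label{ThProduct}
As $N\to\infty$,
\[
\E e^{i\tau\bar D}=\exp\Big(\sum_{k\in\cK}\E S_kf_k\Big)+o(1).
\]
\end{Main}

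The proof is given in Sections \ref{ScSpectrum} and \ref{ScProof}.

\subsection{The two scales of a resonance}
The function $f_k$ varies on the scales $p_k$ and $1/N$. To separate them we write
$f_k=a_k+b_k$, where
\[
a_k(\theta)=\int_{\T^2}G(\theta/p_k,\beta_k,y,z)\,dy\,dz-1 .
\]

\begin{define}
Let $k\in\cK$. A function $f:\R\to\mathbb C$ is a \emph{$k$-pulse of width $w$} if it is
supported in $[-2p_k/\eps,2p_k/\eps]$ and
\[
|f|\le2,\qquad\Lip(f)\ll1/w,\qquad
\Big|\int_If\Big|\ll w\quad\text{for every interval }I .
\]
Its \emph{level} is the number $\sigma=\log_N(|k|/w)$.
\end{define}

Thus $N^{-\sigma}$ is the scale on which $S_kf$ varies as a function of $\alpha$.

\begin{lemma}\label{LmPulses}
The functions $a_k$ and $b_k$ are $k$-pulses of widths $p_k$ and $1/N$ respectively.
\end{lemma}

\begin{proof}
Since $G$ is Lipschitz and $Np_k\ge1$, only the bound on $\int_Ib_k$ needs an argument.
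We have $b_k(\theta)=B(\theta/p_k,N\theta/2)$, where $\Lip(B)\ll1$ and $B$ has period one
and mean zero in its second variable. Freezing the first variable, we see that the
integral of $b_k$ over an interval of length $2/N$ is $O(N^{-2}p_k^{-1})$. The set
$I\cap[-2p_k/\eps,2p_k/\eps]$ consists of $O(Np_k)$ such intervals and one shorter
interval. So $\int_Ib_k=O(1/N)$.
\end{proof}

\subsection{Proof that Theorem \ref{ThProduct} implies Theorem \ref{ThFixed}}
\label{SSImplies}
As $\kappa$ is odd, we have $\int a_k=p_k\Psi(\beta_k)$ with
\[
\Psi(\beta)=\int_\R\int_{\T^2}
\big[\cos\big(\tau\kappa(\omega)\Gamma(\beta,y,z)\big)-1\big]\,dy\,dz\,d\omega .
\]
This function is continuous and even in each variable. By Lemma \ref{LmPulses},
$\int b_k=O(1/N)=O(N^{-\eps}L^dp_k)$. So Theorem \ref{ThProduct}, together with Lemmas
\ref{LmMoments}(a) and \ref{LmWeyl}, gives
\[
\lim_{N\to\infty}\E e^{i\tau\bar D}=\exp\Big(-\bc(1-\eps)^d\int_{\T^{d+2}}\int_\R
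\big[1-\cos\big(\tau\kappa_\eps(\omega)\Gamma(y)\big)\big]\,d\omega\,dy\Big).
\]
Now let $\eps\to0$. The integrand is at most
$\min(2,\tau^2\|\Gamma\|_\infty^2/\omega^2)$, and
$\int_\R(1-\cos(a/\omega))\,d\omega=\pi|a|$ for real $a$. By dominated convergence and
\eqref{RhoGamma}, the right side tends to $e^{-\rho|\tau|}$. On the other hand,
Proposition \ref{PrReduction} and the Cauchy--Schwarz inequality show that
\begin{equation}\label{L1Close}
\lim_{\eps\to0}\limsup_{N\to\infty}\E\big|e^{i\tau D/L^d}-e^{i\tau\bar D}\big|=0 .
\end{equation}
Hence $\E e^{i\tau D/L^d}\to e^{-\rho|\tau|}$ for every $\tau$, and L\'evy's continuity
theorem completes the proof. \qed

\section{Equidistribution at small scales}\label{ScSpectrum}

A pulse is almost constant on scales finer than the one given by its level. A sum
of pulses is almost equal to its mean when it is averaged on a coarser scale. The
next lemma makes both statements precise. We write $\hat H(\xi)$, $\xi\in\Z^d$, for the
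Fourier coefficients of a function $H$ on $\T^d$.

\begin{lemma}\label{LmSpectrum}
\textup{(a)} If $f$ is a $k$-pulse of level at most $s$, then for all $h\in\R^d$
\[
\E\,|S_kf(\alpha+h)-S_kf(\alpha)|\ll p_kN^s|h| .
\]

\textup{(b)} Let $H=\sum_kS_kv_k$, where $k$ runs over a subset of $\cK$ and each $v_k$ is a
$k$-pulse of level at least $s$. Then for $0<R\le N^2$
\[
\sum_{0<|\xi|\le R}|\hat H(\xi)|^2\le R\,N^{-s+o(1)} .
\]
\end{lemma}

\begin{proof}
(a) Let $w$ be the width of $f$. By Lemma \ref{LmMoments}(a), the left side is at most
\[
\int_\R|f(\theta+\ip kh)-f(\theta)|\,d\theta\le|k||h|\int_\R|f'|\ll|k||h|\,p_k/w .
\]

(b) Put $\hat v(z)=\int_\R v(\theta)e(-z\theta)\,d\theta$. We remove the coprimality
condition by M\"obius inversion and expand each periodic sum in its Fourier series:
\[
S_kv(\alpha)=\sum_{r\mid k}\mu(r)\sum_{m\in\Z}v(\ip k\alpha-rm)
=\sum_{r\mid k}\frac{\mu(r)}r\sum_{n\in\Z}\hat v(n/r)\,e(\ip{nk/r}\alpha).
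\]
So $\hat H(\xi)$ is the sum of $\mu(r)r^{-1}\hat v_k(n/r)$ over the triples $(k,r,n)$ with
$r\mid k$ and $nk/r=\xi$. Let $0<|\xi|\le N^2$. In such a triple $n$ divides $\xi$, we have
$1\le r\le N$, and $(n,r)$ determines $k$. By the divisor bound, the sum of $1/r$ over
these triples is at most $N^{o(1)}$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{CS}
\sum_{0<|\xi|\le R}|\hat H(\xi)|^2\le N^{o(1)}\sum_k\sum_{r\mid k}
\bigg(\frac1r\sum_{0<|n|\le rR/|k|}|\hat v_k(n/r)|^2\bigg).
\end{equation}

Fix $k$ and $r$, let $w$ be the width of $v_k$, and put $T=R/|k|$. The inner sum is empty
unless $rT\ge1$. In that case consider the moving average
\[
V(\theta)=2T\int_\theta^{\theta+1/(2T)}v_k .
\]
By \eqref{LargeN} it is supported in an interval of length $\frac12+\frac r2\le r$. Since
$v_k$ is a pulse, $\|V\|_\infty\ll Tw$ and $\|V\|_1\ll p_k$. For $0<|z|\le T$ we have
\[
|\hat V(z)|=\Big|\frac{\sin(\pi z/2T)}{\pi z/2T}\Big|\,|\hat v_k(z)|
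\ge\frac2\pi|\hat v_k(z)| .
\]
By Parseval's identity on an interval of length $r$, the bracket in \eqref{CS} is
\[
\ll\frac1r\sum_{n\in\Z}|\hat V(n/r)|^2=\|V\|_2^2\ll Twp_k\le RN^{-s}p_k .
\]
Finally, each $k$ has at most $N^{o(1)}$ divisors, and $\sum_{k\in\cK}p_k\ll1$.
\end{proof}

\section{Proof of the product formula}\label{ScProof}

\subsection{Windows of levels}
Fix a small $\delta>0$ such that $1/\delta$ is an integer. In this section $N$ is large in
terms of $\delta$, and implied constants do not depend on $\delta$. The levels of $a_k$ and
$b_k$ are
\begin{align*}
\sigma_k&=\log_N(|k|/p_k)=\max_i\ell_i(k)+\sum_i\ell_i(k)+o(1),\\
\sigma_k'&=\log_N(|k|N)=\max_i\ell_i(k)+1+o(1),
\end{align*}
uniformly in $k\in\cK$. By \eqref{LargeN}, $0<\sigma_k\le\sigma'_k\le2$.

We say that $k\in\cK$ is \emph{resonant} if $\alpha\in A_k(2p_k/\eps)$. A resonant $k$ has
exactly one $m$ with $|\theta|\le2p_k/\eps$. A non-resonant $k$ contributes nothing to
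$\bar D$, and $S_ka_k(\alpha)=S_kb_k(\alpha)=0$ for such $k$.

For $s\in\{0,\delta,\dots,2-\delta\}$, let $\cK_s$ be the set of $k\in\cK$ for which
$\sigma_k$ or $\sigma_k'$ lies in the window $(s-\delta,s+\delta]$. Let $\nu_s(\alpha)$ be the
number of resonant $k\in\cK_s$. If $k\in\cK_s$, then $\ell(k)$ lies in the part of $[0,1]^d$
where $\max_i\ell_i+\sum_i\ell_i$ or $\max_i\ell_i+1$ is within $2\delta$ of $s$. This part is
a finite union of polytopes of total volume $O(\delta)$. Hence
$\sum_{k\in\cK_s}p_k\ll\delta$ by Lemma \ref{LmCount}(a), and Lemma \ref{LmMoments} yields
\begin{equation}\label{Nu}
\E\nu_s\ll\delta,\qquad\E\,\nu_s(\nu_s-1)\ll\delta^2 .
\end{equation}

Put $Z=\prod_{k\in\cK}(1+S_kf_k)$. Since $\delta$ is arbitrarily small,
Theorem \ref{ThProduct} is a consequence of the two statements below.

\begin{prop}\label{PrX}
$\E e^{i\tau\bar D}=\E Z+O(\delta)$.
\end{prop}

\begin{prop}\label{PrAlpha}
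$\E Z=\exp\big(\sum_{k\in\cK}\E S_kf_k\big)+O(\delta)$.
\end{prop}

\subsection{Averaging over $x$. Proof of Proposition \ref{PrX}}\label{SSX}
By \eqref{Nu}, outside a set of $\alpha$ of measure $O(\delta)$ we have $\nu_s\le1$ for all $s$.
Fix such an $\alpha$, fix $t$, and list the resonant vectors $k^1,\dots,k^J$ by increasing
length. Two numbers of $(0,2]$ at distance at most $\delta$ lie in a common window.
Applying this to the levels $\sigma'_{k^j}$, we find that $J\le2/\delta$ and
$|k^{j+1}|\ge N^\delta|k^j|$.

We have $e^{i\tau\bar D}=\prod_{j=1}^JF_j(\ip{k^j}x)$, where $F_j$ is a function on $\T$ with
\[
|F_j|=1,\qquad\Lip(F_j)\ll1,\qquad\int_\T F_j=1+S_{k^j}f_{k^j}(\alpha).
\]
In the integral over $x$, replace $x$ by $x+zk^J/|k^J|^2$ and average over $z\in[0,1]$. The
argument of $F_J$ moves by $z$, and the other arguments move by at most $N^{-\delta}$. So
$F_J$ can be replaced by its mean, at the cost of an error $O(JN^{-\delta})$. Repeating
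this for $F_{J-1},\dots,F_1$ gives
$\int e^{i\tau\bar D}dx=Z(\alpha)+O(\delta^{-2}N^{-\delta})$. \qed

\subsection{Averaging over $\alpha$. Proof of Proposition \ref{PrAlpha}}\label{SSAlpha}
We switch the pulses on in the order of their levels. Let
\[
g_k^s=\begin{cases}
1&\text{if }s<\sigma_k,\\
1+S_ka_k&\text{if }\sigma_k\le s<\sigma_k',\\
1+S_ka_k+S_kb_k&\text{if }\sigma_k'\le s,
\end{cases}
\qquad\qquad Z_s=\prod_{k\in\cK}g_k^s .
\]
Then $Z_0=1$ and $Z_2=Z$. Each value of $g_k^s$ is either $1$ or an average of values of $G$,
so $|g_k^s|\le1$. For $s\in\{0,\delta,\dots,2-\delta\}$ define
\[
W_s=\prod_{k\in\cK\setminus\cK_s}g_k^s,\qquad
H_s=\sum_{k\in\cK_s}\big(g_k^{s+\delta}-g_k^s\big).
\]
If $k\notin\cK_s$, then $g_k^{s+\delta}=g_k^s=g_k^{s-\delta}$. Thus $W_s$ involves only pulses
of level at most $s-\delta$, whereas
\begin{equation}\label{HSum}
H_s=\sum_{s<\sigma_k\le s+\delta}S_ka_k+\sum_{s<\sigma'_k\le s+\delta}S_kb_k .
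\end{equation}
Since $g_k^s=1$ for non-resonant $k$, we have $Z_{s+\delta}-Z_s=W_sH_s$ wherever
$\nu_s\le1$. For the same reason, the following bounds hold everywhere:
\begin{equation}\label{Pointwise}
\begin{gathered}
|H_s|\le2\nu_s,\qquad|W_s-Z_s|\le2\nu_s,\\
|Z_{s+\delta}-Z_s-W_sH_s|\le3\nu_s(\nu_s-1).
\end{gathered}
\end{equation}

\begin{lemma}\label{LmCov}
$\E(W_sH_s)-\E W_s\,\E H_s\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $R=N^{s-\delta/2}$. All the factors of $W_s$ are bounded by one, so Parseval's
identity and Lemma \ref{LmSpectrum}(a), summed over $k$, give
\[
\sum_\xi|\hat W_s(\xi)|^2\,|e(\ip\xi h)-1|^2\le2\,\E|W_s(\alpha+h)-W_s(\alpha)|
\ll N^{s-\delta}|h| .
\]
Average this over a centered Gaussian vector $h$ with covariance $R^{-2}\,{\rm Id}$. The
mean of $|e(\ip\xi h)-1|^2$ is $2-2\exp(-2\pi^2|\xi|^2/R^2)$, which exceeds $1$ for $|\xi|>R$.
Hence
\[
\sum_{|\xi|>R}|\hat W_s(\xi)|^2\ll N^{-\delta/2}.
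\]
Lemma \ref{LmSpectrum}(b), applied to each of the two sums in \eqref{HSum}, gives
\[
\sum_{0<|\xi|\le R}|\hat H_s(\xi)|^2\le N^{-\delta/2+o(1)} .
\]
Also $\|W_s\|_2\le1$, and $\|H_s\|_2\ll1$ by \eqref{Nu} and \eqref{Pointwise}. The quantity
in the lemma equals $\sum_{\xi\ne0}\hat W_s(-\xi)\hat H_s(\xi)$. By the Cauchy--Schwarz
inequality in each of the two ranges, its modulus is at most $N^{-\delta/4+o(1)}$.
\end{proof}

By \eqref{Nu} and \eqref{Pointwise}, both $\E H_s$ and $\E W_s-\E Z_s$ are $O(\delta)$, and
$\E Z_{s+\delta}-\E Z_s=\E(W_sH_s)+O(\delta^2)$. With Lemma \ref{LmCov} we obtain
\begin{equation}\label{Recursion}
\E Z_{s+\delta}=(1+\E H_s)\,\E Z_s+O(\delta^2)=e^{\E H_s}\,\E Z_s+O(\delta^2).
\end{equation}
There are $2/\delta$ steps and $\sum_s|\E H_s|\ll1$, so
\[
\E Z_2=\exp\Big(\sum_s\E H_s\Big)\,\E Z_0+O(\delta).
\]
As $\sum_sH_s=\sum_{k\in\cK}S_kf_k$, this is Proposition \ref{PrAlpha}. The proofs of
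Theorems \ref{ThProduct}, \ref{ThFixed} and \ref{ThRandom} are complete. \qed

\section{Other initial distributions}\label{ScDensity}

It is remarked in \cite{DF} that $\lambda$ may be replaced by a measure with a smooth
density. This also follows from the present argument.

\begin{prop}
Theorems \ref{ThRandom} and \ref{ThFixed} hold for every absolutely continuous
probability measure on $X$ and on $\T^{2d}$ respectively.
\end{prop}

\begin{proof}
After conditioning on $(u,U)$, it is enough to show that for an irrational box
\[
\E\big(\chi\,e^{i\tau D/L^d}\big)\to e^{-\rho|\tau|}\,\E\chi
\qquad\text{for all }\chi\in L^1(\T^{2d}).
\]
By density we may take $\chi=e(\ip n\alpha+\ip{n'}x)$, and by Theorem \ref{ThFixed} we may
assume $(n,n')\ne0$. In view of \eqref{L1Close}, it then suffices to check that
$\E(\chi e^{i\tau\bar D})=O(\delta)$ for large $N$.

In \S\ref{SSX}, discard also the set $\{\nu_1\ge1\}$, which has measure $O(\delta)$. Then
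$|k^j|\ge N^\delta$ for all $j$, so the translations of $x$ used there change $\chi$ by
$O(|n'|N^{-\delta})$. We get $\E(\chi e^{i\tau\bar D})=\E(\chi Z)+O(\delta)$. If $n'\ne0$,
then $\E(\chi Z)=0$ because $Z$ does not depend on $x$.

If $n'=0$, replace $Z_s$ and $W_s$ in \S\ref{SSAlpha} by $\chi Z_s$ and $\chi W_s$. The bounds
\eqref{Pointwise} are unchanged. So is the proof of Lemma \ref{LmCov} for $s\ge\delta$, with
constants depending on $n$, because $|\chi(\alpha+h)-\chi(\alpha)|\le2\pi|n||h|$. Hence
\eqref{Recursion} holds for $s\ge\delta$. Starting from
$\E(\chi Z_\delta)=\E\chi+O(\E\nu_0)=O(\delta)$, it gives $\E(\chi Z)=O(\delta)$.
\end{proof}

\begin{remark}\label{RkOne}
The normalization can be checked for $d=1$. If $A,B\in[0,1]$, then
$\Gamma(A/2,B/2,\cdot)$ is the convolution of the indicators of two arcs of lengths $A$
and $B$, minus its mean $AB$. The area of a trapezoid shows that its $L^1$ norm is
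$2AB(1-A)(1-B)$. So $\int|\Gamma|=1/18$, and \eqref{RhoGamma} gives $\rho=1/(3\pi)$, the
value found in \cite[Theorem 2]{Borda}.
\end{remark}

\end{document}
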